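\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BE}{{\mathbb E}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\mi}{m_{\rm in}}
\newcommand{\mo}{m_{\rm out}}
\newcommand{\hi}{h_{\rm in}}

\begin{document}

\title{On the lifetime of temporary triples\\ in the Newtonian three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let a single body and a binary, with arbitrary masses and negative total
energy, meet in $\R^3$ under Newtonian gravitation, and let $T$ be the lifetime
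of the resulting triple. We prove that, for any interval of incoming speeds,
the Liouville flux of the encounters with $T>t$ lies between two positive
multiples of $t^{-2/3}$. This establishes the exponent predicted in stellar
dynamics, without any ergodicity or random phase hypothesis. For the lower
bound we construct, for all masses and in every interval of incoming speeds,
solutions that arrive hyperbolically and leave parabolically. Two examples deal
with scattering experiments and with randomly started triples.
\end{abstract}

\noindent
{\em Keywords:} three-body problem, chaotic scattering, lifetime distribution,
Liouville flux, capture, triple collision

\vspace{0.1cm}
\noindent
2020 Mathematics Subject Classification: Primary 70F07; secondary 70F16, 37N05.

\section{Introduction}

The lifetime law of three-body scattering, which originates in \cite{AAO} and
\cite{Hut}, concerns a single star that meets a binary too slowly to disrupt
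it. The three bodies may then stay together for a long time $T$ before one of
them escapes. The law says that, for a random encounter,
\begin{align}\label{law}
\BP(T>t)\asymp t^{-2/3},\qquad t\to\infty,
\end{align}
so that the mean lifetime is infinite. Its usual explanation is short. A body
ejected with a small binding energy $\varepsilon$ comes back after a time of
order $\varepsilon^{-3/2}$. If (i) the ejection energies have a positive density
near zero, and (ii) the tail of $T$ is that of a single excursion, then
\eqref{law} follows.

Exponential tails have also been reported \cite{MT}, but later simulations show
algebraic ones \cite{ORS,MTL,Da}, and \eqref{law} is now part of the statistical
theory of the three-body problem \cite{Kol}. For the Kepler map, a model of a
restricted problem, it was derived in \cite{BGS} under a random phase
assumption. The available derivations are reviewed in \cite{Sh}, where (i) and
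(ii) are singled out and (ii) is noted to be purely a hypothesis. Indeed, an
orbit can also live long by making many excursions or by sticking to invariant
tori, and the dynamics responsible for this are not understood.

Hypothesis (i) is not evident either. It requires solutions that arrive with
the given speed and leave with speed zero. Solutions with different types of
past and future behaviour have been constructed near triple collision for an
open set of masses \cite{Mo89,Mo07}, and in a nearly integrable regime of large
angular momentum when the masses are not all equal \cite{GMPS}. For
\eqref{law} one needs them for arbitrary masses and at prescribed incoming
speeds.

To our knowledge, neither bound in \eqref{law} has been proved for Newton's
equations. We prove both, for all masses. The upper bound replaces (ii) by an
identity of the type of Kac's formula \cite{Kac}: flux times sojourn time equals
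phase volume. The volume available to a triple of age at most $t$ that is going
to return is only $O(t^{1/3})$. For the lower bound we pass close to the
collinear triple collision, along a connection whose transversality can be
verified for all masses at once.

Section~2 sets up the model and contains the theorems and their proofs. In
Section~3 they are applied to two kinds of random initial conditions.

\section{The main result}

Three bodies with masses $m_i$ and positions $x_i\in\R^3$ move under Newton's
law with gravitational constant $1$. Their centre of mass rests at the origin.
Put
\[
M:=\sum_i m_i,\quad U:=\sum_{i<j}\frac{m_im_j}{|x_i-x_j|},\quad
\rho^2:=\sum_i m_i|x_i|^2,\quad L:=\sum_i m_i\,x_i\times\dot x_i .
\]
For $\{i,j,k\}=\{1,2,3\}$, $i<j$, the Jacobi coordinates of {\em channel\/} $k$ are
\[
u:=x_j-x_i,\qquad y:=x_k-\frac{m_ix_i+m_jx_j}{M'},\qquad r:=|y|,
\]
where $M':=m_i+m_j$. With $\mi:=m_im_j/M'$ and $\mo:=m_kM'/M$ one has
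$\rho^2=\mi|u|^2+\mo r^2$. When no channel is named, we mean $k=3$.

\medskip\noindent
{\bf (A.1)}~The masses are arbitrary positive numbers, and the total energy has
a fixed value $E<0$.
\medskip

Let $\cM$ be the $11$-dimensional energy level and $\mu$ its Liouville measure.
We continue solutions through binary collisions by regularization, and use the
following classical facts \cite{SM,SS}. A regularized solution exists until it
meets a triple collision, which is possible only if $L=0$. Binary collisions can
accumulate only at a triple collision. On compact time intervals without triple
collision, solutions depend continuously on the initial state. The states
leading to collisions form a null set \cite{Sa}, so the flow $\phi_t$ preserves
$\mu$.

\medskip\noindent
{\bf (A.2)}~The {\em beam\/} $\cB\subset\cM$ consists of the solutions with
$0<|L|<\Lambda$ for which, as $t\to-\infty$, the vector $u$ stays bounded,
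$r\to\infty$, and $|\dot y|$ has a limit in $(v_1,v_2)$. Here
$0\le v_1<v_2<\infty$, $0<\Lambda\le\infty$, and $v_1>0$ if $\Lambda=\infty$.

\medskip\noindent
{\bf (A.3)}~The {\em interaction region\/} is $K:=\{\rho\le R\}$, where
$R\ge R_0$. The constant $R_0$, given in \eqref{R0} below, depends only on the
masses and $E$.
\medskip

Let $\cB_K$ be the union of the orbits of the beam that meet $K$. For such an
orbit, the {\em lifetime\/} $T\in[0,\infty]$ is the length of the smallest time
interval containing all its visits to $K$, and $\rho^*$ is the supremum of $\rho$
over that interval. For $z\in\cB_K$ let $\alpha(z)\in\R$ be the time elapsed since
the first visit. The {\em flux\/} of an invariant Borel set $B\subset\cB_K$ is
\[
\nu(B):=\mu\{z\in B:\ 0\le\alpha(z)<1\},
\]
the phase volume of $B$ that arrives at $K$ per unit time. We regard $\nu$ as a
measure on orbits $\gamma$. For measurable $f\ge0$ one has Campbell's formula
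\begin{align}\label{camp}
\int_{\cB_K}f\,d\mu=\int\nu(d\gamma)\int_\R f(\gamma(t))\,dt .
\end{align}
Indeed, by the invariance of $\mu$, the left-hand side equals
$\sum_{n\in\mathbb Z}\int_{\{0\le\alpha<1\}}f\circ\phi_{n+t}\,d\mu$ for every $t$, and it
remains to integrate over $t\in[0,1]$.

\begin{theorem}\label{main}
Assume {\bf (A.1)}--{\bf (A.3)}. Then $0<\nu(\cB_K)<\infty$, and there are
constants $0<c<C<\infty$ such that
\begin{align}\label{tail}
c\,t^{-2/3}\le\nu(T>t)\le C\,t^{-2/3},\qquad t\ge1 .
\end{align}
Moreover, for $x\ge R$,
\begin{align}\label{size}
\frac cx\le\nu(\rho^*>x)\le\frac Cx,\qquad
\int_{\{\rho^*\le x\}}T\,d\nu\le Cx^{1/2}.
\end{align}
\end{theorem}

\begin{remark}\rm
The constants depend on the data in {\bf (A.1)}--{\bf (A.3)}. The theorem gives
the exact order of the tail; we do not prove that $t^{2/3}\nu(T>t)$ converges.
The interval of speeds may be arbitrarily short and $\Lambda$ arbitrarily small,
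but we do not treat a single value of the speed or of $L$.
\end{remark}

The lower bounds depend on the following existence result. In Chazy's notation,
it says that $HE_3^-\cap PE_3^+$ meets every beam.

\begin{theorem}\label{capture}
Under {\bf (A.1)} and {\bf (A.2)}, the beam contains a planar solution for which
$u$ stays bounded, $r\to\infty$ and $\dot y\to0$ as $t\to+\infty$.
\end{theorem}

The proofs use five auxiliary results. The first two concern the motion far
from $K$, and the other three concern triple collision. The letters $c,C$ denote
positive constants that may change from line to line.

Since $U\ge|E|$, at any time some two bodies are within distance
$d:=\sum_{i<j}m_im_j/|E|$. For $b\ge2d$ put, in the coordinates of channel $k$,
\[
F_k(b):=\{|u|\le d,\ r>b\}.
\]
On this set the other two distances exceed $d$. Hence the three sets $F_k(b)$ are
open and disjoint, a solution can enter or leave one of them only through $r=b$,
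and $\rho$ is bounded outside their union. Put
\[
h:=\tfrac12|\dot y|^2-M/r,\qquad \hi:=\tfrac12|\dot u|^2-M'/|u|,\qquad
l:=y\times\dot y .
\]
Expanding $U$ in powers of $u/r$, we obtain in $F_k(b)$
\begin{align}\label{far}
\ddot y=-\frac{My}{r^3}+f,\qquad \ddot u=-\frac{M'u}{|u|^3}+g,\qquad
\mi\hi+\mo h+W=E,
\end{align}
where $r^4f$, $r^3g$ and $r^3W$ are smooth functions of $(u,y/r,1/r)$, up to
$1/r=0$. As $h\ge-M/r$, we have $\hi<0$ for large $r$, and so
$|u\times\dot u|^2\le2M'd$. Therefore
\begin{align}\label{ang}
|\mo l-L|\le C\quad\mbox{in $F_k(b)$, for $b$ large.}
\end{align}

\begin{proposition}\label{pfar}
For every $\Lambda'<\infty$ there is a $b(\Lambda')$ such that the following holds
for $b\ge b(\Lambda')$ and solutions with $|L|\le\Lambda'$, while they are in $F_k(b)$.

{\rm(a)} On an interval where $r$ is monotone, $\frac12\dot r^2-M/r$ varies by at
most $C(\inf r)^{-2}$.

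{\rm(b)} A state with $\dot r>0$ is either {\em returning} ($r$ rises to a maximum and
falls back to $b$), or $r$ increases to infinity. In the latter case $\dot r$ has a
limit, and the state is {\em parabolic} if the limit is zero and {\em hyperbolic}
otherwise. The returning and the hyperbolic states form open sets, and the limit
is continuous on the hyperbolic set.

{\rm(c)} During a stay in $F_k(b)$ of finite length, $\dot r^2\le3M/r$.

{\rm(d)} In a motion on a fixed line, the close pair collides in every time
interval of length $C$.

Moreover, under {\bf (A.2)}, $|L|$ is bounded on $\cB_K$ for any $R$.
\end{proposition}

\noindent{\sc Proof.}
By \eqref{far} and \eqref{ang},
\[
\ddot r=|l|^2r^{-3}-Mr^{-2}+O(r^{-4})=-Mr^{-2}+O(r^{-3}).
\]
Multiplying by $\dot r$ and integrating gives (a). For large $b$ we have
$M/(2r^2)\le-\ddot r\le3M/(2r^2)$. This gives the alternatives in (b), and also
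(c), by integration from the maximum of $r$. A state is returning if and only if
$\dot r$ becomes negative, which is an open condition. By (a), it is hyperbolic if
and only if $\frac12\dot r^2-M/r>Cr^{-2}$ at some time on its way out, which is
open as well. The continuity of the limit also follows from (a). In (d) the
separation lies in $[0,d]$, and between collisions its second derivative is at
most $-M'/(2d^2)$.

For the last assertion we may assume $v_1>0$. Take an orbit of the beam with
large $|L|$, and fix $b$ as in \eqref{ang}. Consider the maximal interval
$(-\infty,t_1)$ on which the orbit is in $F_3(b)$ and $v_1^2/4<h<v_2^2$. There
$|\dot y|\le C$, so $r\ge|l|/|\dot y|\ge c|L|$. Also,
\[
\frac{d^2}{dt^2}\,r^2=4h+2M/r+O(r^{-3})\ge v_1^2 .
\]
Hence $r^2\ge c^2|L|^2+v_1^2(t-t_0)^2/2$, where $t_0\le t_1$ is the point of
minimum of $r$. Since $\dot h=\dot y\cdot f=O(r^{-4})$, the variation of $h$ is
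$O(|L|^{-3})$. Thus, for large $|L|$, we have $t_1=\infty$ and the orbit misses
$K$.\qed

\medskip
Put $b_1:=b(1)$ and
\begin{align}\label{R0}
R_0:=(\mi d^2+\mo b_1^2)^{1/2}.
\end{align}
Let $\cO$ be the set of $z\in\cM$ with $|L|<1$ for which there is a $t\ge0$ such
that $\phi_tz\in F_3(b_1)$ and, on $[0,t]$, one has $\dot r>0$ and body~3 has no
collision. This set is open. By Proposition~\ref{pfar} it splits into returning,
parabolic and hyperbolic parts $\cO_R$, $\cO_P$ and $\cO_H$, of which the first and
the last are open. For $z\in\cO$ let $r^*(z)\le\infty$ be the supremum of $r$ up to
the first zero of $\dot r$.

The next result is our substitute for hypothesis (i). It allows the binary to
collide arbitrarily often.

\begin{proposition}\label{plip}
Every $z_*\in\cO_P$ has a coordinate ball $N\subset\cO$ around it such that, for
some $c>0$,
\[
r^*(z)\ge c/|z-z'|,\qquad z\in N,\ z'\in N\cap\cO_P .
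\]
\end{proposition}

\noindent{\sc Proof.}
We use the Kustaanheimo--Stiefel variables \cite{SS}. In them
$u={\sf L}(\xi)\xi$, where $\xi\in\R^4$, the matrix ${\sf L}(\xi)$ is linear in $\xi$, and
$q:=|\xi|^2=|u|$. With $dt=q\,ds$, and primes denoting $d/ds$,
\begin{align}\label{KS}
\xi''=\tfrac12\hi\xi+\tfrac12q\,{\sf L}(\xi)^{T}g,\qquad 2|\xi'|^2=M'+\hi q .
\end{align}
After $\hi$ is eliminated by the energy relation, the system for
$(\xi,\xi',y,\dot y)$ is smooth as long as body~3 has no collision. We fix a
smooth lift of the initial states near $z_*$ to these variables.

Consider the region
\[
P:=\{r>b_2,\ \dot r>0,\ |h|r<\epsilon_0\}\subset F_3(b_1).
\]
First $\epsilon_0\le M/2$ will be chosen small, and then $b_2$ large. Up to
\eqref{ineq} inclusive, the constants depend only on the masses and $E$. By
Proposition~\ref{pfar}(a), a parabolic orbit satisfies
\begin{align}\label{par}
|h|\le Cr^{-2}.
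\end{align}
So the orbit of $z_*$ is in $P$ when $r=2b_2$. Shift $s$ so that this happens at
$s_0:=b_2^{3/2}$. Take $N$ so small that, at $s=s_0$, all orbits from $N$ are in
$P$ and have $r<3b_2$.

In $P$, the quantity $r\dot r^2=2M+2hr-|l|^2/r$ lies in $[M/2,3M]$. Hence an orbit
can leave $P$ only through $|h|r=\epsilon_0$, and $w:=r^{3/2}$ has $\dot w\asymp1$.
Further, $\hi$, $\xi$ and $\xi'$ are bounded in $P$, and \eqref{KS} gives
$q''\ge M'-Cq$. Integration shows that
\[
c(s-s_0)-C\le t(s)-t(s_0)\le d\,(s-s_0).
\]
Consequently $w\asymp s$ as long as the orbit stays in $P$.

Put $n:=y/r$ and $\varpi^2:=(\mo h-E)/(2\mi)\asymp1$. Since
$\dot y=\dot rn+l\times n/r$, $\dot h=\dot y\cdot f$ and $\dot l=y\times f$, the equations
in $P$ take the form
\begin{gather*}
\xi''=-\varpi^2\xi+w^{-2}\Phi_1,\qquad h'=w^{-3}\Phi_2,\qquad
(n,l)'=w^{-4/3}\Phi_3,\\
w'=\tfrac32|\xi|^2\,(2M+2hr-|l|^2/r)^{1/2}.
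\end{gather*}
The $\Phi_i$ are functions of $(\xi,n,l,hr,r^{-1/2})$, bounded together with their
first derivatives. Let $\delta$ denote the derivative along a unit vector at a point
of $N$, for fixed $s$. Put
\begin{gather*}
A:=(|\delta\xi'|^2+\varpi^2|\delta\xi|^2)^{1/2},\qquad B:=|\delta w|/s,\\
G:=|\delta n|+|\delta l|,\qquad H:=|\delta h|,\qquad Y:=A+B+G+s^{2/3}H .
\end{gather*}
We have $|\delta r|/r\le CB$ and $|\delta(hr)|\le Cs^{2/3}H+C\epsilon_0B$. Differentiating
the equations therefore gives, with one constant $C_0$ and for almost all $s$,
\begin{equation}\label{ineq}
\begin{gathered}
H'\le C_0s^{-3}Y,\qquad G'\le C_0s^{-4/3}Y,\qquad A'\le C_0H+C_0s^{-2}Y,\\
(sB)'\le C_0(A+G+s^{2/3}H)+C_0(\epsilon_0+s^{-2/3})B .
\end{gathered}
\end{equation}
Arrange that $C_0(\epsilon_0+s_0^{-2/3})\le1$, and put
\[
C_1:=2C_0+1,\qquad C_2:=C_0(C_1+4)+2,\qquad C_3:=C_1+C_2+4 .
\]
Shrinking $N$ if necessary, let $\kappa>0$ bound $A,B,G,H$ at $s=s_0$, uniformly on
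$N$. We claim that, while the orbit is in $P$,
\begin{align}\label{boot}
H<2\kappa,\qquad G<2\kappa s,\qquad A<C_1\kappa s,\qquad B<C_2\kappa s .
\end{align}
Up to a first failure of \eqref{boot} we have $Y\le C_3\kappa s$, and \eqref{ineq}
yields
\begin{align*}
H&\le\kappa(1+C_0C_3/s_0), & G&\le\kappa(1+2C_0C_3s^{2/3}),\\
A&\le\kappa(1+2C_0s+C_0C_3\log s), & sB&\le\kappa s_0+(C_2-1)\kappa s^2 .
\end{align*}
For $s_0$ large, independently of $\kappa$, these bounds imply \eqref{boot}. So no
failure occurs.

Now join $z'$ to $z$ by a segment, of length $\varepsilon$. If none of the orbits from
this segment ever leaves $P$, then $r^*(z)=\infty$. Otherwise let $s_1$ be the first
value of $s$ at which one of them does. By \eqref{par} for $z'$ and the first bound
in \eqref{boot},
\[
\epsilon_0\le Cs_1^{2/3}\,(2\kappa\varepsilon+s_1^{-4/3}),
\]
with $C$ independent of $b_2$. For $b_2$ large it follows that
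$s_1^{2/3}\ge c/\varepsilon$. The orbit of $z$ is still moving outwards at $s_1$, so
$r^*(z)\ge c\,s_1^{2/3}\ge c/\varepsilon$.\qed

\medskip
We turn to triple collision. By a {\em collinear\/} solution we mean one that
moves on a fixed line, in the order $x_1\le x_2\le x_3$. Until body~3 has a
collision, such a solution satisfies
\begin{align}\label{conc}
\ddot r=-\frac M{M'}\Bigl(\frac{m_1}{(x_3-x_1)^2}+\frac{m_2}{(x_3-x_2)^2}\Bigr)
\le-\frac M{r^2},
\end{align}
by Jensen's inequality. The next argument counts binary collisions, a familiar
device in the collinear problem, cf.\ \cite{MW}.

\begin{proposition}\label{pcol}
There is a collinear solution $\gamma^-$ of energy $E$ that behaves as in
{\bf (A.2)} for $t\to-\infty$ and ends in a triple collision. Before that
collision, $\dot r<0$ and body~3 does not collide.
\end{proposition}

\noindent{\sc Proof.}
Fix $v\in(v_1,v_2)$ and put $u_0:=m_1m_2/(|E|+\mo v^2/2)<d$. For large $r_0$, take
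the collinear state of energy $E$ with $u=u_0$, $\dot u=0$, $r=r_0$ and $\dot r<0$.
It has $\dot r^2=v^2+O(1/r_0)$. By Proposition~\ref{pfar}(a) in reversed time, its
past is as required for all $r_0$ in some half-line $[r_1,\infty)$.

By \eqref{conc}, body~3 has a first collision in the future, and $\dot r<0$ until
then. Suppose this collision is binary for every $r_0\ge r_1$. The number of
collisions of bodies 1 and 2 between time zero and that collision is then finite.
It is locally constant in $r_0$, because a binary collision on the line is a
simple zero of the regularizing variable, see \eqref{KS}. So it is constant. But
the time needed to reach $r=b_1$ tends to infinity with $r_0$, and by
Proposition~\ref{pfar}(d) so does the number of collisions. This contradiction
proves the assertion.\qed

\medskip
To pass by the collision we use McGehee's variables \cite{McG} for the planar
problem. Identify the plane with $\C$. Let $e_1$ be Euler's central configuration
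on the real axis, in the order $1,2,3$, and let $e_2$ be a real configuration such
that $e_1,e_2$ are orthonormal in the mass metric. Up to rotation, a planar
configuration of nearby shape is
\[
\rho\,(e_1+\zeta e_2)/(1+|\zeta|^2)^{1/2},\qquad \zeta=\zeta_1+i\zeta_2 .
\]
Let $r_{ij}$ be the mutual distances in $e_1$ and $U_0:=U(e_1)$. On real
configurations, the quadratic form $\sum_{i<j} m_im_j(x_i-x_j)^2/r_{ij}^3$ has the
eigenvector $e_1$, with eigenvalue $U_0$. Write $U_0(1+\beta)$ for its other
eigenvalue. Taylor expansion gives
\[
\tilde U(\zeta):=\rho U=U_0\bigl(1+\tfrac12\zeta\cdot D\zeta\bigr)+O(|\zeta|^3),\qquad
D:={\rm diag}(3+2\beta,-\beta).
\]
It is classical that $\beta>0$. In fact, the equations of a central configuration
give
\[
(m_1+m_2)r_{12}^{-3}=U_0+m_3(r_{23}^{-2}-r_{13}^{-2})/r_{12}>U_0,
\]
and likewise for the pair $2,3$. So the trace $\sum_{i<j}(m_i+m_j)r_{ij}^{-3}$ of the
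form exceeds $2U_0$.

Put $V:=\rho^{1/2}\dot\rho$, $\omega:=\rho^{-1/2}L$ (now a scalar),
$Z:=\rho^{3/2}\dot\zeta$ and $\|Z\|:=|Z|/(1+|\zeta|^2)$. We regard $\zeta$ and $Z$ as vectors
in $\R^2$ and write $J$ for rotation by a right angle. In the time $\tau$ given by
$dt=\rho^{3/2}d\tau$, Newton's equations become an autonomous analytic system
\begin{equation}\label{mcg}
\begin{aligned}
V_\tau&=\tfrac12V^2+\omega^2+\|Z\|^2-\tilde U, &\qquad \omega_\tau&=-\tfrac12V\omega,\\
Z_\tau&=-\tfrac12VZ-2\omega JZ+U_0D\zeta+O(|\zeta|^2+|Z|^2), & \zeta_\tau&=Z .
\end{aligned}
\end{equation}
The function
\[
\eta:=\tfrac12(V^2+\omega^2+\|Z\|^2)-\tilde U
\]
equals $\rho$ times the energy, and $\eta_\tau=V\eta$. The points with $\eta<0$ are thus
identified with planar states of energy $E$, up to rotation, by $\rho=\eta/E$.

Put $V_0:=(2U_0)^{1/2}$. The system has the rest points $p^\pm$ at which
$V=\pm V_0$ and the other variables vanish. The eigenvalues at $p^+$ are $V_0$,
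$-V_0/2$ and the roots of
\[
x^2+\tfrac12V_0x=U_0(3+2\beta),\qquad x^2+\tfrac12V_0x=-U_0\beta .
\]
Those at $p^-$ have the opposite signs. Both points are therefore hyperbolic. The
manifolds $W^s(p^+)$ and $W^u(p^-)$ have dimension $4$, and they lie in
$\{\eta=0\}$ because $\eta_\tau=V\eta$. The manifolds $W^u(p^+)$ and $W^s(p^-)$ have
dimension $2$ and belong to the collinear subsystem $\omega=\zeta_2=Z_2=0$. Every
collinear solution ending in triple collision converges to $p^-$, see \cite{McG}.

Euler's parabolic homographic solution gives an orbit from $p^-$ to $p^+$,
\[
\Gamma:\quad \zeta=Z=0,\quad V=V_0\sin(\theta/2),\quad \omega=V_0\cos(\theta/2),\qquad
-\pi<\theta<\pi,
\]
on which $\theta_\tau=\omega$. The use of such connections to get past triple
collision with small angular momentum is due to Moeckel \cite{Mo89}. We need the
following property of $\Gamma$.

\begin{proposition}\label{ptr}
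For all positive masses, the hypersurfaces $W^u(p^-)$ and $W^s(p^+)$ of
$\{\eta=0\}$ meet transversally along $\Gamma$.
\end{proposition}

\noindent{\sc Proof.}
The variational equations along $\Gamma$ split into a $(V,\omega)$-part and a
$(\zeta,Z)$-part. Since $\omega^2=U_0(1+\cos\theta)$, the second part reads
\begin{align}\label{var}
\zeta_{\theta\theta}+2J\zeta_\theta=\frac{D\zeta}{1+\cos\theta}.
\end{align}
Let $\mathcal E^\pm$ be the three-dimensional space of its solutions for which
$(\zeta,\omega\zeta_\theta)\to0$ as $\theta\to\pm\pi$. These are the $(\zeta,Z)$-parts of the two
tangent spaces, so it suffices to show that $\mathcal E^+\ne\mathcal E^-$.

The point $\theta=\pi$ is a regular singular point of \eqref{var}. Its indicial
equations are $x(x-1)=2(3+2\beta)$ and $x(x-1)=-2\beta$. The positive root $\lambda$ of
the first satisfies $\lambda>3$, and the other three roots have real parts less than
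$1$. Frobenius' method therefore gives solutions
\[
\zeta^+=(\pi-\theta)^\lambda\varphi(\theta-\pi)\ \mbox{ near }\pi,\qquad
\zeta^-=(\theta+\pi)^\lambda\varphi(\theta+\pi)\ \mbox{ near }-\pi,
\]
with the same function $\varphi$, holomorphic near $0$, and $\varphi(0)=(1,0)$. The
nondegenerate skew form
$\zeta_\theta\cdot\chi-\zeta\cdot\chi_\theta+2J\zeta\cdot\chi$ is constant on pairs of solutions.
Letting $\theta\to\pm\pi$, we see that $\zeta^\pm$ spans the skew-orthogonal complement
of $\mathcal E^\pm$. So if $\mathcal E^+=\mathcal E^-$, then $\zeta^-=a\zeta^+$ on
$(-\pi,\pi)$ for some $a\ne0$.

Assume this, and continue $\zeta^+$ as a $\C^2$-valued function to the upper and
lower half-planes, where \eqref{var} has no singularities. Comparing the two
expansions gives
\begin{align}\label{floq}
\zeta^+(\theta+2\pi)=a\,e^{\mp i\pi\lambda}\zeta^+(\theta),\qquad \pm{\rm Im}\,\theta>0 .
\end{align}
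As $|{\rm Im}\,\theta|\to\infty$, equation \eqref{var} tends exponentially fast to
$\zeta_{\theta\theta}+2J\zeta_\theta=0$, whose solutions are combinations of $1$ and
$e^{\pm2i\theta}$. In either half-plane, the shift by $2\pi$ acts on the space of
solutions. Its matrix in terms of the Cauchy data at a point $\theta$ thus tends to
the identity as $|{\rm Im}\,\theta|\to\infty$. Its eigenvalues do not depend on that point,
so they all equal $1$.

By \eqref{floq}, $ae^{i\pi\lambda}=ae^{-i\pi\lambda}=1$. Hence $\lambda$ is an integer,
$\lambda\ge4$, and $\zeta^+$ is entire and $2\pi$-periodic. Comparison with the limiting
equation along vertical lines gives $\zeta^+=O(e^{2|{\rm Im}\,\theta|})$. The components
of $\zeta^+$ are therefore trigonometric polynomials of degree at most $2$. The
second one vanishes at $\pi$ to order at least $\lambda+1\ge5$, so it is identically
zero. The second row of \eqref{var} now shows that the first component is
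constant. This contradicts its expansion at $\pi$.\qed

\begin{remark}\rm
Equation \eqref{var} is the case of eccentricity one of the equation of Meyer and
Schmidt \cite{MS}; see \cite{HO} for its index theory. Monodromy along a parabolic
homographic solution (Lagrange's) was used in \cite{Ts} to prove
non-integrability.
\end{remark}

Near $p^+$ we use coordinates $(X,\sigma,\eta)\in\R^4\times\R\times\R$. Here $X$ and $\sigma$
are the stable and unstable linear coordinates in the variables $(\omega,\zeta,Z)$,
chosen so that the linearized flow strictly decreases $|X|$. Fix a small
$\delta>0$. For $0<\delta'\le\delta$, the local manifold $W^u(p^+)$ meets
$\{\eta=-\delta'\}$ in an arc, which is a graph over $\sigma$. We denote it by
$\psi(\sigma)$, $|\sigma|\le\delta$. Its points are collinear states of energy $E$ with
$\dot r>0$, and $\psi(0)$ lies on the homothetic solution $\omega=\zeta=Z=0$.

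\begin{proposition}\label{pshad}
Let $z^-\in W^s(p^-)$ have $\eta<0$, and let $N^-$ be a neighbourhood of $z^-$. Let
$0<\delta'\le\delta$, $\varepsilon>0$, and let $\sigma_1\ne\sigma_2$ lie in $(-\delta,\delta)$.
Then there is a continuous path of planar states of energy $E$, with $L\ne0$, all
of which have earlier passed through $N^-$. It stays within distance $\varepsilon$ of
the arc of $\psi$ between $\sigma_1$ and $\sigma_2$, and its endpoints are within
distance $\varepsilon$ of $\psi(\sigma_1)$ and $\psi(\sigma_2)$.
\end{proposition}

\noindent{\sc Proof.}
Consider the box
\[
\{|X|\le\delta,\ |\sigma|\le\delta,\ -\delta'\le\eta\le0\}.
\]
As $\delta$ is small, the vector field points strictly inwards on $|X|=\delta$, and
strictly outwards on $|\sigma|=\delta$ and on $\eta=-\delta'$. The face $\eta=0$ is invariant.
Every point outside the local stable manifold leaves the box, and its exit point
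depends continuously on it. In the face $\eta=0$, the local stable manifold is a
graph over $X$. The points on its two sides leave through $\sigma=\delta$ and
$\sigma=-\delta$, respectively.

By Proposition~\ref{ptr}, the interior of this face contains a short compact arc
$\mathcal A\subset W^u(p^-)$, with $\omega>0$, whose endpoints lie on opposite sides of
the stable manifold. Take a $4$-disc in $N^-\cap\{\eta<0\}$ that is transversal to
$W^s(p^-)$ at $z^-$. By the inclination lemma \cite{PM}, its forward images contain
discs converging to any given compact disc in $W^u(p^-)$. So they contain arcs
$\mathcal A_n$ converging uniformly to $\mathcal A$.

For large $n$, the arc $\mathcal A_n$ lies in the box and has $\omega>0$ and $\eta<0$. Its
exit points form a continuous path from the face $\sigma=\delta$ to the face
$\sigma=-\delta$. Take a subpath along which $\sigma$ goes from $\sigma_1$ to $\sigma_2$
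and stays between them. It lies in the face $\eta=-\delta'$. Since $\eta\to0$ uniformly
on $\mathcal A_n$ and $\eta_\tau=V\eta$, the time that its points have spent in the box
tends to infinity uniformly. Any limit point of these subpaths thus has its whole
backward orbit in the box, and so belongs to the local manifold $W^u(p^+)$. For
large $n$ the subpath has the required properties.\qed

\medskip
\noindent{\sc Proof of Theorem \ref{capture}.}
We prove more: {\em for any $R>0$ there is a path of planar states in
$\cO\cap\cB\cap\{\rho<R\}$ that joins $\cO_H$ to $\cO_R$.} Since these two sets are open
and disjoint, the path meets $\cO_P$, which gives the theorem.

Let $\gamma^-$ be the solution from Proposition~\ref{pcol}, and $z^-$ a point on it
close to $p^-$. By Proposition~\ref{pfar}(b) in reversed time, $z^-$ has a
neighbourhood $N^-$ in which every state with $L\ne0$ belongs to $\cB$. The time
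reversal of $\gamma^-$ lies in $W^u(p^+)$. So we can choose $\delta'<R|E|$ so small
that it passes through a point $\psi(\sigma_1)$ with $|\sigma_1|<\delta$. Then
$\psi(\sigma_1)\in\cO_H$.

Let $\Sigma$ be the set of $\sigma$ such that, in the whole future of $\psi(\sigma)$, one
has $\dot r>0$ and body~3 has no collision. Any collision of body~3 is preceded by
negative values of $\dot r$: at a binary collision $\dot r\to-\infty$, and at a triple
one $r\to0$. Together with \eqref{conc}, this shows that $\sigma\notin\Sigma$ if and
only if $\dot r$ becomes negative before body~3 collides. Hence $\Sigma$ is closed.

For $\sigma\in\Sigma$ we have $r\to\infty$ by \eqref{conc}, so the solution eventually
stays in one of the sets $F_k(b_1)$. The order of the bodies excludes $k=2$, and
Proposition~\ref{pfar}(d) excludes $k=1$. Thus $\psi(\Sigma)\subset\cO$.

We have $\sigma_1\in\Sigma$. On the other hand $0\notin\Sigma$, since the homothetic
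solution of negative energy collapses again. Consider the component of $\Sigma$
containing $\sigma_1$, and its endpoint nearest to $0$. As $\cO$ is open, there is a
$\sigma_2\notin\Sigma$ just beyond this endpoint such that the whole arc of $\psi$
between $\sigma_1$ and $\sigma_2$ lies in $\cO$. Necessarily $\psi(\sigma_2)\in\cO_R$.
Proposition~\ref{pshad}, with $\varepsilon$ small, gives the desired path.\qed

\begin{remark}\rm
Proposition~\ref{pcol} also applies with the roles of bodies 1 and 3
interchanged, and with any interval of speeds. Let $\psi(\sigma_1)$ lie on the time
reversal of that solution. Proposition~\ref{pshad} then shows that, for all
masses, every beam contains a nonempty open set of {\em exchange\/} orbits, on
which body~1 escapes with a speed in any prescribed open interval.
\end{remark}

\noindent{\sc Proof of Theorem \ref{main}.}
We start with the upper bounds. By Proposition~\ref{pfar}, $|L|\le\Lambda'<\infty$ on
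$\cB_K$. Choose $b\ge b(\Lambda')$ so large that $K$ meets none of the sets $F_k(b)$.
Then choose $R_1$ such that $\rho\le R_1$ outside the sets $F_k(b+1)$.

The velocities range over $\R^6$, so integrating them out gives
\begin{align}\label{core}
\mu(\rho\le R_1)=C\int_{\rho\le R_1}(E+U)_+^2\,du\,dy<\infty,
\end{align}
because $|u|^{-2}$ is locally integrable in $\R^3$. By Proposition~\ref{pfar}(a),
every orbit of $\cB_K$ crosses the shell $b<r<b+1$ on its way in with uniformly
bounded speed. It thus spends time at least $c$ in $\{\rho\le R_1\}$, and
\eqref{camp} shows that $\nu(\cB_K)<\infty$.

Next consider the sets
\[
S_k(x):=F_k(b)\cap\{|L|\le\Lambda',\ \dot r^2\le3M/r,\ r\le x\}.
\]
For fixed $(y,\dot y)$, integration over $\dot u$ contributes the factor
\[
C(E+U-\mo|\dot y|^2/2)_+^{1/2}\le C|u|^{-1/2},
\]
whose integral over $|u|\le d$ is finite. By \eqref{ang}, the component of $\dot y$
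orthogonal to $y$ is $O(1/r)$. Hence
\begin{align}\label{vol}
\mu(S_k(x))\le C\int_0^xr^2\cdot r^{-1/2}\cdot r^{-2}\,dr\le Cx^{1/2}.
\end{align}

Let $t\ge1$, and let $z\in\cB_K$ satisfy $0\le\alpha(z)<\min(T,t)$. If $\rho>R_1$ at $z$,
then $z$ lies between two visits to $K$. It therefore belongs to a stay of finite
length in some $F_k(b)$, which began less than $t$ time units earlier. By
Proposition~\ref{pfar}(c), the derivative of $r^{3/2}$ is bounded during this stay,
and $z\in S_k(Ct^{2/3})$. Now \eqref{camp}, \eqref{core} and \eqref{vol} give
\[
t\,\nu(T>t)\le\int\min(T,t)\,d\nu
=\mu\bigl(0\le\alpha<\min(T,t)\bigr)\le Ct^{1/3}.
\]
This is the upper bound in \eqref{tail}. In particular, $T<\infty$ for $\nu$-almost
all orbits.

In the same way, the states with $0\le\alpha<T$ on orbits with $\rho^*\le x$ lie in
$\{\rho\le R_1\}\cup\bigcup_kS_k(Cx)$. This proves the last bound in \eqref{size}. For
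large $x$, Proposition~\ref{pfar}(c) shows that $\rho^*>x$ implies $T>cx^{3/2}$.
Therefore $\nu(\rho^*>x)\le C/x$.

For the lower bounds, consider the open subset
\[
\Omega:=\cO\cap\cB\cap\{\rho<R\}
\]
of the spatial energy level $\cM$. By the proof of Theorem~\ref{capture}, one of its
components meets both $\cO_R$ and $\cO_H$. Join two such points by a smooth embedded
arc in $\Omega$ and take a tubular neighbourhood. This gives a smooth embedding
$\Psi:[0,1]\times Q\to\Omega$, with $Q$ a closed ball in $\R^{10}$, such that
\[
\Psi(0,p)\in\cO_R,\qquad \Psi(1,p)\in\cO_H,\qquad p\in Q .
\]
Let $a(p)$ be the least $a$ with $\Psi(a,p)\notin\cO_R$. Then $\inf_pa(p)>0$, and
$\Psi(a(p),p)\in\cO_P$ because $\cO_H$ is open.

The part of $\cO_P$ in the image of $\Psi$ is compact. Cover it by finitely many
balls from Proposition~\ref{plip}. For all small $\varepsilon$ and all $p\in Q$ we obtain
\[
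\Psi(a,p)\in\cO_R,\quad r^*(\Psi(a,p))\ge c/\varepsilon
\qquad\mbox{if }\ a(p)-\varepsilon<a<a(p).
\]
By Fubini's theorem, the set $\Omega_\varepsilon$ of these states satisfies
\begin{align}\label{low}
\mu(\Omega_\varepsilon)\ge c\,\varepsilon .
\end{align}
A solution starting in $\Omega_\varepsilon$ starts in $K$, reaches $r\ge c/\varepsilon$ and returns
to $r=b_1$. There it is again in $K$, by \eqref{R0}. By Proposition~\ref{pfar}(c) this
takes time more than $c\,\varepsilon^{-3/2}$.

Finally, $\alpha$ is locally bounded on $\Omega$. Indeed, by Proposition~\ref{pfar}(b) in
reversed time, all orbits close to a given orbit of the beam stay outside $K$
before some common time. So $0\le\alpha\le t_1$ on the image of $\Psi$, for some
$t_1<\infty$, and each orbit spends time at most $t_1$ in $\Omega_\varepsilon$. From
\eqref{camp} and \eqref{low},
\[
c\,\varepsilon\le t_1\,\nu\bigl(T>c\,\varepsilon^{-3/2},\ \rho^*>c/\varepsilon\bigr).
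\]
This gives the lower bounds in \eqref{tail} and \eqref{size} for large $t$ and $x$.
The remaining values follow by monotonicity.\qed

\begin{remark}\rm
Theorem~\ref{main} also holds for the planar problem, with its own Liouville
measure. In \eqref{core} the exponent $2$ becomes $1$, and $|u|^{-1}$ is locally
integrable in $\R^2$. The integrand in \eqref{vol} becomes
$r\cdot r^{-1/2}\cdot r^{-1}$, and $Q$ has dimension $6$. The rest of the proof is
unchanged.
\end{remark}

\section{Examples}

We now translate the theorem into statements about random encounters and about
randomly started triples.

\begin{example}\rm
In a scattering experiment the incoming speed $v$ is usually measured in units
of the critical speed $v_c$, at which the total energy would vanish for the given
binary. In our normalization,
\[
\Bigl(\frac v{v_c}\Bigr)^2=\frac{\mo v^2}{\mo v^2+2|E|}.
\]
Assumption {\bf (A.2)} thus allows $v/v_c$ to range over any open interval whose
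closure lies in $(0,1)$, with no restriction on the impact parameter. If the
angular momentum is bounded, the interval may extend to $0$, which is the limit
of hard binaries.

Let $\BP$ be a probability measure on the orbits of $\cB_K$ whose density with
respect to $\nu$ is bounded away from zero and infinity. Theorem~\ref{main} gives
\eqref{law}, and so for $p>0$
\[
\BE\,T^p<\infty\quad\mbox{if and only if}\quad p<2/3 .
\]
In contrast, the total time spent in $K$ has a finite mean, by \eqref{camp} and
\eqref{core}. From \eqref{tail}, \eqref{size} and Markov's inequality we also get, for
$0<\varepsilon<1$,
\begin{align*}
\limsup_{t\to\infty}\BP\bigl(\rho^*\le\varepsilon t^{2/3}\bigm|T>t\bigr)&\le C\varepsilon^{1/2},\\
\limsup_{t\to\infty}\BP\bigl(\rho^*>\varepsilon^{-1}t^{2/3}\bigm|T>t\bigr)&\le C\varepsilon .
\end{align*}
A triple that lives longer than $t$ therefore typically makes an excursion of size
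comparable to $t^{2/3}$, and of duration comparable to $t$. Sticking to invariant
tori of bounded size cannot affect the order of the tail. In this sense
hypothesis (ii) of Section~1 is correct.
\end{example}

\begin{example}\rm
Suppose instead that the initial state is chosen in $K$, according to the
microcanonical law $\BP:=\mu(\,\cdot\cap K)/\mu(K)$. This is well defined by
\eqref{core}. Let $T^+:=\sup\{t\ge0:\phi_tz\in K\}$ be the decay time.

Fix any beam. The set $\Omega_\varepsilon$ in \eqref{low} lies in $K$, and on it
$T^+>c\,\varepsilon^{-3/2}$. By \eqref{camp} and \eqref{tail}, $T^+$ is finite almost
everywhere on that set. Hence
\[
\BP(t<T^+<\infty)\ge c\,t^{-2/3},\qquad t\ge1 .
\]
So, for all masses, the mean decay time is infinite even among the triples that
do decay, as was argued in \cite{AAO}. We claim no matching upper bound for this
ensemble. It weights each orbit by the time that it spends in $K$, which gives
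more weight to orbits that linger near invariant tori.
\end{example}

\begin{thebibliography}{99}

\bibitem{AAO} Agekian, T.A., Anosova, Zh.P. and Orlov, V.V. (1983).
Decay time of triple systems. {\em Astrophysics} {\bf 19}, 66--70.

\bibitem{BGS} Borgonovi, F., Guarneri, I. and Sempio, P. (1988).
Long-time decay properties of Kepler map. {\em Nuovo Cimento B} {\bf 102}, 151--158.

\bibitem{Da} Dandekar, Y., Springer, E., Zard, S., Trani, A.A., Kol, B. and
Birnholtz, O. (2026). Planar three-body problem: theoretical predictions and
simulation results. arXiv:2608.30414.

\bibitem{GMPS} Guardia, M., Mart\'in, P., Paradela, J. and Seara, T.M. (2022).
Hyperbolic dynamics and oscillatory motions in the 3 body problem.
arXiv:2207.14351.

\bibitem{HO} Hu, X. and Ou, Y. (2016). Collision index and stability of elliptic
relative equilibria in planar $n$-body problem.
{\em Comm. Math. Phys.} {\bf 348}, 803--845.

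\bibitem{Hut} Hut, P. (1993). Binary--single-star scattering. III. Numerical
experiments for equal-mass hard binaries. {\em Astrophys. J.} {\bf 403}, 256--270.

\bibitem{Kac} Kac, M. (1947). On the notion of recurrence in discrete stochastic
processes. {\em Bull. Amer. Math. Soc.} {\bf 53}, 1002--1010.

\bibitem{Kol} Kol, B. (2021). Flux-based statistical prediction of three-body
outcomes. {\em Celestial Mech. Dynam. Astronom.} {\bf 133}, 17.

\bibitem{MTL} Manwadkar, V., Trani, A.A. and Leigh, N.W.C. (2020). Chaos and L\'evy
flights in the three-body problem. arXiv:2004.05475.

\bibitem{McG} McGehee, R. (1974). Triple collision in the collinear three-body
problem. {\em Invent. Math.} {\bf 27}, 191--227.

\bibitem{MS} Meyer, K.R. and Schmidt, D.S. (2005). Elliptic relative equilibria in
the $N$-body problem. {\em J. Differential Equations} {\bf 214}, 256--298.

\bibitem{MW} Meyer, K.R. and Wang, Q. (1995). The collinear three-body problem with
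negative energy. {\em J. Differential Equations} {\bf 119}, 284--309.

\bibitem{MT} Mikkola, S. and Tanikawa, K. (2007). Correlation of macroscopic
instability and Lyapunov times in the general three-body problem. arXiv:0704.2671.

\bibitem{Mo89} Moeckel, R. (1989). Chaotic dynamics near triple collision.
{\em Arch. Rational Mech. Anal.} {\bf 107}, 37--69.

\bibitem{Mo07} Moeckel, R. (2007). Symbolic dynamics in the planar three-body
problem. {\em Regul. Chaotic Dyn.} {\bf 12}, 449--475.

\bibitem{ORS} Orlov, V.V., Rubinov, A.V. and Shevchenko, I.I. (2010). Disruption of
the three-body gravitational systems: lifetime statistics. arXiv:1004.2506.

\bibitem{PM} Palis, J. and de Melo, W. (1982).
{\em Geometric Theory of Dynamical Systems.} Springer, New York.

\bibitem{Sa} Saari, D.G. (1971, 1973). Improbability of collisions in Newtonian
gravitational systems, I, II. {\em Trans. Amer. Math. Soc.} {\bf 162}, 267--271;
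{\bf 181}, 351--368.

\bibitem{Sh} Shevchenko, I.I. (2010). Hamiltonian intermittency and L\'evy flights
in the three-body problem. {\em Phys. Rev. E} {\bf 81}, 066216.

\bibitem{SM} Siegel, C.L. and Moser, J.K. (1971).
{\em Lectures on Celestial Mechanics.} Springer, Berlin.

\bibitem{SS} Stiefel, E.L. and Scheifele, G. (1971).
{\em Linear and Regular Celestial Mechanics.} Springer, Berlin.

\bibitem{Ts} Tsygvintsev, A. (2001). The meromorphic non-integrability of the
three-body problem. {\em J. Reine Angew. Math.} {\bf 537}, 127--149.

\end{thebibliography}

\end{document}
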